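\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,hyperref}
\def\norm#1{\|#1\|}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\px}{\partial_x}
\newcommand{\pt}{\partial_t}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\sg}{\nabla_{\omega}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dirac}{\boldsymbol{\delta}}
\def\MC{\mathcal}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Growth of Sobolev norms and Energy transfer]{Growth of Sobolev norms and Energy transfer for the higher-order KdV-type flow}
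\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper concerns the periodic higher-order KdV-type equation
\[\pt u+(-1)^{j+1}\px^{2j+1}u+\tfrac12\px(u^2)=0,\qquad j\ge2.\]
For every $s>-\frac j2$ other than $0$ and $j$, we construct smooth solutions whose $H^s$ norm grows from arbitrarily small to arbitrarily large. Thus there are both forward and inverse cascades, the latter even in the symplectic phase space $H^{-1/2}$, where the flow is nonsqueezing. More generally, after rescaling the frequencies, any distribution of the $H^s$ norm over the frequencies can be carried approximately to any other. The mechanism is Arnold diffusion. Two resonant clusters of low modes generate a horseshoe, and its itinerary is used as a feedback control which drives a third cluster of high modes against the nonlinear detuning. The clusters are found as rational points outside a thin subset of the resonant variety.
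\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We study the long time behavior of real-valued solutions to
\begin{equation}\label{eq:kdv}
\pt u+(-1)^{j+1}\px^{2j+1}u+\tfrac12\px(u^2)=0,\qquad (t,x)\in\R\times\T,
\end{equation}
where $j\in\N$ and $\T=\R/2\pi\Z$. The first two members of this family are the KdV and Kawahara equations. The flow $S_H(t)$ conserves
\[\int_\T u\,dx,\qquad \int_\T u^2\,dx,\qquad H[u]=\frac1{2\pi}\int_\T \frac12(\px^ju)^2-\frac16u^3\,dx.\]
We always take the mean to be zero. Then \eqref{eq:kdv} is the Hamiltonian flow of $H$ on the symplectic phase space $H_0^{-1/2}$, and the last two conservation laws keep small solutions small in $L^2$ and in $H^j$. Our aim is to show that, for $j\ge2$, this fails at every other regularity $s>-\frac j2$, and to determine which transfers of energy between frequencies are possible.

\subsection{Growth of Sobolev norms}
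Hirayama \cite{Hirayama} proved that \eqref{eq:kdv} is locally well-posed in $H^s$ for $s\ge-\frac j2$. These solutions are global, by the I-method arguments of Colliander et al.\ \cite{CKSTT1} for $j=1$, Kato \cite{Kato} for $j=2$, and Hong and Kwak \cite{HK} for $j\ge3$. The method gives bounds on negative Sobolev norms which grow polynomially in time; see \cite{Staffilani} for bounds of the same type on high norms for KdV-type equations. When $j=1$, complete integrability gives bounds which are uniform in time, for all integers $s\ge0$ and also for $-1\le s<1$ \cite{KVZ}.

Whether Sobolev norms actually grow in non-integrable equations is a problem emphasized by Bourgain \cite{Bourgain2}. For the cubic NLS on $\T^2$, Colliander et al.\ \cite{CKSTT3} obtained growth from arbitrarily small to arbitrarily large when $s>1$. See \cite{GK} for the time of growth and \cite{Hani,GHHMP} for $0<s<1$. On the circle, growth is known for equations with weak dispersion, such as the half-wave equation \cite{GG} and a fractional quasilinear NLS \cite{MM}, and for equations with suitably chosen external potentials \cite{Giuliani}. Recent preprints of Chen \cite{Chen1,Chen2} construct infinite cascades for the half-wave equation and for the cubic NLS on $\T^2$. In the opposite direction, Bernier and Gr\'ebert \cite{BG} showed that typical small solutions of generalized KdV equations are stable for very long times. To our knowledge, arbitrarily large growth was not known for \eqref{eq:kdv} for any $j$ and $s\ge-\frac j2$.

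Our first main result is the following.

\begin{theorem}[Growth of Sobolev norms]\label{thm:growth}
Let $j\ge2$, $s>-\frac j2$ and $s\notin\{0,j\}$. There are smooth mean zero solutions $u^{(n)}$ of \eqref{eq:kdv} and times $T_n>0$ such that
\[\norm{u^{(n)}(0)}_{H^s}\to0\qquad\text{and}\qquad\norm{u^{(n)}(T_n)}_{H^s}\to\infty.\]
Consequently, for $s>-\frac j2$, the zero solution is Lyapunov stable in $H_0^s$ if and only if $s=0$ or $s=j$.
\end{theorem}

In particular, for $-\frac j2<s<0$ the bounds in \cite{Kato,HK} cannot be made uniform in time, even for small data.

\subsection{Energy transfer}
Kuksin \cite{Kuksin} brought Gromov's nonsqueezing theorem into the study of Hamiltonian PDEs as an obstruction to the transfer of energy. It was then proved for the cubic NLS by Bourgain \cite{Bourgain1}, for KdV by Colliander et al.\ \cite{CKSTT2}, and for \eqref{eq:kdv} with $j\ge2$ in \cite{HK}. (It fails for general symplectomorphisms of a Hilbert space \cite{Abb}.) Nonsqueezing prevents all the solutions in a ball from emptying a given mode at the same time. It leaves open what individual solutions can do, and our second result addresses this question.

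For $u=\sum_{k\neq0}u_ke^{\ii kx}$ and $L\ge1$, the distribution of the $H^s$ norm at the frequency scale $L$ is the measure
\[\mu_L[u]=\sum_{k>0}k^{2s}|u_k|^2\,\dirac_{k/L}.\]

\begin{theorem}[Energy transfer]\label{thm:main}
Let $j\ge2$ and $s>-\frac j2$. Let $\mu_0,\mu_1$ be finite nonnegative Borel measures on $(0,\infty)$. If $s\in\{0,j\}$, assume that they have the same total mass. Then there are smooth mean zero solutions $u^{(n)}$ of \eqref{eq:kdv}, times $T_n>0$ and scales $L_n\to\infty$ such that
\[\mu_{L_n}[u^{(n)}(0)]\to\mu_0\qquad\text{and}\qquad\mu_{L_n}[u^{(n)}(T_n)]\to\mu_1\]
when tested against bounded continuous functions on $[0,\infty)$.
\end{theorem}

The assumption for $s\in\{0,j\}$ is forced by the conservation laws. Theorem \ref{thm:growth} follows by taking $\mu_0=0$ and $\mu_1$ of arbitrarily large mass. With $s=-\frac12$, we see that every neighborhood of the origin in the symplectic phase space has an unbounded forward orbit.

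\begin{remark}
For $s\notin\{0,j\}$ and each $C_1>1$, the proof gives $C_2$ and arbitrarily small data such that $\norm{u(T)}_{H^s}\ge C_1\norm{u(0)}_{H^s}$ for some $T\le\norm{u(0)}_{H^s}^{-C_2}$. We do not construct a single unbounded solution, and we do not treat the endpoint $s=-\frac j2$.
\end{remark}

Let us explain the difficulty and the idea of the proof. The construction in \cite{CKSTT3} uses resonances at the lowest order of the normal form. For \eqref{eq:kdv}, the lowest order term is integrable, and it only shifts the frequencies. Energy can be exchanged only through resonances of high order, and the shift detunes such a resonance as soon as a tiny fraction of the energy has moved. A resonant cluster of modes therefore obeys, roughly,
\[\dot\sigma=g(\sigma)\sin\theta,\qquad\dot\theta=\nu(\sigma),\qquad|g|\ll|\nu|,\]
where $\sigma$ is the transferred fraction and $\theta$ is the resonant phase. By itself, $\sigma$ merely oscillates.

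We add two clusters of much lower frequency, whose joint dynamics has a horseshoe. They contribute to $\dot\theta$ a very small term whose average depends on the itinerary in the horseshoe. We choose the itinerary so that $\theta$ turns more slowly while $\sigma$ increases and more quickly while $\sigma$ decreases. After many turns, $\sigma$ has drifted from near $0$ to near $1$.

This is a form of Arnold diffusion \cite{Arnold}. The idea of producing a slow drift by switching between orbits of a chaotic fast system comes from Gelfreich and Turaev \cite{GT} and Br\"annstr\"om and Gelfreich \cite{BrG}. Horseshoes generated by coupled resonances were used for PDEs by Giuliani et al.\ \cite{GGMP}, to obtain chaotic exchanges among modes of comparable size. Since \eqref{eq:kdv} has no parameter to adjust, all the nondegeneracy which we need has to come from the choice of integer frequencies.

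\subsection{Notations}
From now on $j\ge2$, $q=2j$ and $p=2j+1$. We equip the space $H_0^s$ of real mean zero functions with the norm $\norm u_s^2=\sum_{k>0}k^{2s}|u_k|^2$. The symplectic gradient is $(\sg F)_k=\ii k\,\partial F/\partial u_{-k}$. Thus \eqref{eq:kdv} reads
\[\pt u=\sg H(u)=\MC Lu-\tfrac12\px(u^2),\qquad(\MC Lu)_k=\ii k^pu_k.\]
A monomial $u_{k_1}\cdots u_{k_d}$ is \emph{resonant} if $\sum k_i=\sum k_i^p=0$. For a vector $\xi$ we write $\Sigma_m(\xi)=\sum_i\xi_i^m$. The standard basis vectors are $e_i$, and $\one_E=\sum_{i\in E}e_i$. The bounded Lipschitz distance between finite measures on $[0,\infty)$ is denoted by $\operatorname{dist}$.

Given $s>-\frac j2$, we fix $s_0$ and $\delta$ such that
\begin{equation}\label{eq:delta}
-\tfrac j2<s_0<\min(s,0),\qquad0<\delta<\min\big(\tfrac12,\ j+2s_0,\ -s_0,\ s-s_0\big),
\end{equation}
and also $\delta<s$ if $s>0$. In Sections \ref{sec:normal} and \ref{sec:transfer} there is one large parameter $L$. The constants in $\lesssim$, $\sim$ and $O(\cdot)$ are independent of $L$, and $o(1)$ refers to $L\to\infty$.

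In Section \ref{sec:algebra}, we study the resonances and choose the frequencies. In Section \ref{sec:normal}, we construct the normal form and derive the equations for the high cluster. Theorem \ref{thm:main} is proved in Section \ref{sec:transfer}. The horseshoe is constructed in Appendix \ref{sec:horseshoe}.

\section{Algebraic analysis of the resonances}\label{sec:algebra}
For $r\ge3$, consider the resonant variety
\[X_r=\{\xi\in\mathbb C^r:\Sigma_1(\xi)=\Sigma_p(\xi)=0\}.\]
A point is singular exactly when $\xi_1^q=\dots=\xi_r^q$. Hence $X_r$ is the cone over a hypersurface of degree $p$ in $\mathbb P^{r-2}$ with finitely many singular points, and it is irreducible for $r\ge5$. Opposite pairs and zeros give smooth real points, so the real points are then Zariski dense.

For $E\subset\{1,\dots,r\}$ with $2\le|E|\le r-2$, put
\[a_E=\sum_{i\in E}\xi_i,\qquad b_E=\sum_{i\in E}\xi_i^p,\qquad D_E=\frac{a_E}{a_E^p-b_E}.\]
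Then $D_E=D_{E^c}$ on $X_r$. Consider the trees with leaves $1,\dots,r$ whose other vertices have degree three. Each internal edge splits the leaves into two sets $E,E^c$. The weight of a tree is the product of $D_E$ over its internal edges, and the \emph{amplitude} $A_r(\xi)$ is the sum of the weights of all trees. In particular $A_3=1$. The corresponding sums over rooted trees are given by
\begin{equation}\label{eq:tree}
W_{\{i\}}=1,\qquad W_E=D_E\sum_{\{E',E''\}}W_{E'}W_{E''},
\end{equation}
where we sum over the partitions of $E$ into two nonempty sets. For $|E|=r-1$, the sum in \eqref{eq:tree} equals $A_r$.

The nonvanishing of $A_r$ on $X_r$ is the Zakharov--Schulman criterion for non-integrability \cite{ZS}. We verify it by adding one small frequency at a time, as in Weinberg's soft limit \cite{Weinberg}.

\begin{lemma}\label{lem:amplitude}
For $r\ge5$, $A_r$ is a well-defined, nonzero rational function on $X_r$.
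\end{lemma}
\begin{proof}
Call a smooth point of $X_r$ \emph{good} if all $\xi_i$, all denominators $a_E^p-b_E$, $A_r(\xi)$ and $\Sigma_{1-q}(\xi)$ are nonzero. If $\xi$ is good, the implicit function theorem gives an analytic curve $(\xi(t),t)\in X_{r+1}$ with $\xi(0)=\xi$. On this curve $D_{\{i,r+1\}}=\xi_i^{1-q}/(pt)+O(1)$, and the denominators of all other splittings have nonzero limits. A tree has at most one edge which splits off a set $\{i,r+1\}$. Collapsing this set to the leaf $i$ gives an arbitrary tree with $r$ leaves. Therefore
\[A_{r+1}(\xi(t),t)=\frac{\Sigma_{1-q}(\xi)}{pt}A_r(\xi)+O(1),\]
and $(\xi(t),t)$ is good for small $t\ne0$. It remains to find a good point with $r=3$ or $4$.

\textbf{Case I.} $p=5$. The three cube roots of unity form a good point.

\textbf{Case II.} $p\ge9$. The point $(\ii e^{-\ii\phi},-\ii e^{\ii\phi},-2\sin\phi)$ lies on $X_3$ if $2(-1)^j\sin p\phi=(2\sin\phi)^p$. On $[\frac{5\pi}{6p},\frac{7\pi}{6p}]$ the left side takes all values in $[-1,1]$, while $0<2\sin\phi\le\frac{7\pi}{27}<0.82$. So there is a solution. It is good because $|\xi_1|=|\xi_2|=1$ and $|\xi_3|^{1-q}>2$.

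\textbf{Case III.} $p=7$. Let $\xi_1,\dots,\xi_4$ be the roots of $T^4+tT^2-T+t^2$, with $t\ne0$ small. Newton's identities show that $\xi\in X_4$. Put $m=\xi_1\xi_2$ and $y=(\xi_1+\xi_2)^2$. Then $m^2-(y+t)m+t^2=0$, so
\[D_{\{1,2\}}^{-1}=7m(y-m)^2=7t^2(y-t).\]
The three splittings correspond to the roots $y$ of the resolvent $F(y)=y^3+2ty^2-3t^2y-1$. Hence no denominator vanishes, and $A_4=-F'(t)/(7t^2F(t))=\frac47$. As $t\to0$, one $\xi_i$ tends to zero and the others tend to the cube roots of unity. Thus $\xi$ is good.
\end{proof}

The frequency shifts are described by
\[D(n,m)=\frac{n+m}{(n+m)^p-n^p-m^p},\qquad B(n,m)=D(n,m)+D(n,-m).\]
For a vector $\xi$ we put $B_{il}(\xi)=B(\xi_i,\xi_l)$ if $i\ne l$, and $B_{ii}(\xi)=\frac12D(\xi_i,\xi_i)=\xi_i^{-q}/(2^p-2)$.

\begin{lemma}\label{lem:B}
The function $B$ is symmetric, even in each variable, homogeneous of degree $-q$ and continuous on $\R^2\setminus\{0\}$. As $k/n\to0$,
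\begin{equation}\label{eq:B}
B(n,k)=n^{-q}\Big(\beta_0+\beta_1\frac{k^2}{n^2}+O\Big(\frac{k^4}{n^4}\Big)\Big),\qquad\beta_0=\frac{3-p}p,\quad\beta_1=\frac{p^2-1}{12p}.
\end{equation}
\end{lemma}
\begin{proof}
By \cite[Lemma 2.1]{HK}, $D(n,m)^{-1}=nmQ(n,m)$, where $Q$ is a symmetric form of even degree with no nontrivial real zero. Since $nm$ divides $Q(n,m)-Q(n,-m)$, the first assertion follows. The second follows from the expansion
\[D(1,t)=\frac1{pt}+\frac{3-p}{2p}+\frac{(p-1)(p-5)}{12p}t+\frac{p^2-1}{24p}t^2+O(t^3).\qedhere\]
\end{proof}

Now we choose the frequencies. Let $r\ge6$ be even. A \emph{configuration} is a point
\[(k,\xi)\in V=(X_r\times X_r\times\mathbb C^3)\times X_r.\]
We denote the index sets of the three parts of $k$ by $C_1,C_2,C_*$. The vectors $k^{(\alpha)}=(k_i)_{i\in C_\alpha}$, $\alpha=1,2$, are the low clusters, and $\xi$ is the high cluster. The three frequencies indexed by $C_*$ will be used to tune the low clusters into resonance.

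Let $\Lambda\subset\Z^{3r+3}$ be generated by the indicator vectors of the three clusters. For $\ell\in\Z^{3r+3}$, let $|\ell|$ be its $\ell^1$ distance to $\Lambda$. If $(f_i)$ are the coordinates of a configuration, put $a(\ell)=\sum\ell_if_i$ and $b(\ell)=\sum\ell_if_i^p$. These depend only on $\ell$ modulo $\Lambda$.

\begin{definition}
A rational configuration is \emph{$R$-generic} if $a(\ell)\ne0$ for $1\le|\ell|\le R$, and the system
\begin{equation}\label{eq:pair}
n+n'=a(\ell),\qquad n^p+(n')^p=b(\ell)
\end{equation}
has no rational solution for $3\le|\ell|\le R$.
\end{definition}

\begin{remark}\label{rem:generic}
If $a\ne0$, then $n^p+(a-n)^p$ is a strictly monotone function of $|n-\frac a2|$. Hence, for an $R$-generic configuration and $|\ell|\le R$, the rational solutions of \eqref{eq:pair} are only the obvious ones. Either $\ell\in\Lambda$ and $n'=-n$; or $|\ell|=1$ and $\{n,n'\}=\{0,\pm f_i\}$; or $|\ell|=2$ and both $n,n'$ are among the numbers $\pm f_i$.
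\end{remark}

For $\alpha,\alpha'\in\{1,2\}$, put $a_{\alpha\alpha'}=-\sum_{i\in C_\alpha,\,l\in C_{\alpha'}}k_ik_lB_{il}(k)$.

\begin{proposition}\label{prop:freq}
Let $\mu_0,\mu_1$ be as in Theorem \ref{thm:main} and let $\ep_0>0$. There are an even $r\ge6$, $N\in\N$ and $d_1,\dots,d_r\in\{0,\pm1\}$ with the following property. For every $R$ there is a rational configuration $(k,\xi)$ such that $(k,L\xi)$ is integral and $R$-generic for infinitely many $L\in\N$, and:

{\rm(a)} $\xi_i(\sigma+d_i)>0$ for $0<\sigma<1$, and the measures
\[\mu^\xi_\sigma=\frac1N\sum_i|\xi_i|^{2s}\xi_i(\sigma+d_i)\,\dirac_{|\xi_i|}\]
satisfy $\operatorname{dist}(\mu_0^\xi,\mu_0)<\ep_0$ and $\operatorname{dist}(\mu_1^\xi,\mu_1)<\ep_0$.

{\rm(b)} $\sum_{i,l}\xi_i\xi_lB_{il}(\xi)(\sigma+d_l)>0$ for $0\le\sigma\le1$.

{\rm(c)} $k_l>0$ for $l\in C_*$, and every vector in $\R^2$ is a combination with positive coefficients of the three vectors $\big(\sum_{i\in C_\alpha}k_iB(k_i,k_l)\big)_{\alpha=1,2}$, $l\in C_*$.

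{\rm(d)} The amplitudes of the three clusters and the numbers $a_{11}$, $a_{12}$, $\Sigma_3(k^{(1)})$, $\Sigma_{1-q}(\xi)$, $\Sigma_{-1-q}(\xi)$ are nonzero.
\end{proposition}

It is essential that $r$ does not depend on $R$.

\begin{proof}
\textbf{Step 1.} After arbitrarily small changes, we may assume that $\mu_0,\mu_1$ are finitely supported, that each has at least two atoms, and that
\begin{equation}\label{eq:moments}
\int(t^{-2s},t^{q-2s})\,d(\mu_1-\mu_0)(t)=0.
\end{equation}
To obtain \eqref{eq:moments} when $s\notin\{0,j\}$, note that no nonzero linear functional is bounded on the points $\pm(t^{-2s},t^{q-2s})$, $t>0$. Their convex hull is therefore $\R^2$. So any defect in \eqref{eq:moments} is cancelled by a finitely supported signed measure of arbitrarily small total variation, whose two parts we add to $\mu_1$ and $\mu_0$. When $s\in\{0,j\}$, one equation is the hypothesis on the masses. The other is arranged with a small multiple of $\dirac_t-\dirac_1$, where $t$ is very large or very small.

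\textbf{Step 2.} We find a smooth real point of $V$ satisfying the open conditions (a)--(c). Let $\varpi=\sum w_l\dirac_{t_l}$ be a finitely supported positive measure on $\R\setminus\{0\}$, with $|t_1|\ne|t_2|$ and $\int t\,d\varpi=\int t^p\,d\varpi=0$. Take $Nw_l+O(1)$ copies of each $t_l$, and possibly one more entry in $(0,1)$. For large $N$, the inverse function theorem lets us move the copies of $t_1,t_2$ by $O(1/N)$ so that $\Sigma_1=\Sigma_p=0$. The resulting point is smooth.

For the low clusters, note that the rational function $B(t,1)$ is nonzero, finite at $0$ and vanishes at infinity. So it has poles, and we can choose $k_l>0$, $l\in C_*$, such that the three functions $tB(t,k_l)$ have disjoint nonempty sets of poles. Together with $t$ and $t^p$, they are five linearly independent odd functions. Hence their integrals against $\varpi$ can be prescribed arbitrarily, since a negative weight at $t$ can be replaced by a positive weight at $-t$. We prescribe $(1,0,-1,0,0)$ for the first cluster and $(0,1,-1,0,0)$ for the second. The construction above then gives (c). Appending zeros, we obtain such clusters of every sufficiently large length.

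For the high cluster, let $\varpi$ have mass $t^{-2s-1}\mu_1(\{t\})$ at $t>0$ and mass $t^{-2s-1}\mu_0(\{t\})$ at $-t$. This is allowed by \eqref{eq:moments}. Put $d_i=0$ for the positive entries and $d_i=-1$ for the negative ones. Add the entry $\xi_1=N^{-m}$, with $d_1=1$, where
\[m(j-1)>1\qquad\text{and}\qquad m(-2s-1)<1.\]
Such an $m$ exists because $s>-\frac j2$. We choose the multiplicities so that $r$ is even. The extra entry contributes $O(N^{-1-m(2s+1)})\to0$ to $\mu_\sigma^\xi$, so (a) holds for large $N$. By Lemma \ref{lem:B}, the sum in (b) equals $(\sigma+1)N^{m(q-2)}/(2^p-2)+O(N^2)$, so (b) holds too. We fix $N$ so large that $r$ is also large enough for the low clusters and for Step 4.

\textbf{Step 3.} Condition (d) holds on a nonempty Zariski open subset of the irreducible variety $V$. For the amplitudes this is Lemma \ref{lem:amplitude}. The functions $a_{11}$, $\Sigma_{1-q}$ and $\Sigma_{-1-q}$ blow up along real points at which exactly one entry tends to zero. The cubic $\Sigma_3$ cannot vanish on an irreducible hypersurface of degree $p>3$. Finally, if $k^{(2)}$ is replaced by $tk^{(2)}$, then \eqref{eq:B} gives $t^{q+1}a_{12}\to-\beta_1\Sigma_3(k^{(1)})\Sigma_{-1-q}(k^{(2)})$ as $t\to\infty$.

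\textbf{Step 4.} We use two facts from number theory.
\begin{itemize}
\item A smooth projective hypersurface over $\Q$ of odd degree $p$ and sufficiently large dimension has rational points \cite{Birch} and satisfies weak approximation \cite{Skinner}.
\item If $\Theta$ is a thin set of rational points of a geometrically irreducible variety $V$, there is a finite set of primes $\mathfrak p$ such that $\Theta$ is not dense in $\prod V(\Q_{\mathfrak p})$ \cite[Theorem 3.5.3]{Serre}.
\end{itemize}
The first fact gives weak approximation on the smooth locus of $X_r$. Indeed, given finitely many smooth local points of the projective hypersurface, choose a transverse hyperplane through each. By Bertini's theorem, these can be simultaneously approximated by a rational hyperplane which cuts out a smooth section. That section has local points near the given ones, and the first fact applies to it. We pass to the cone by approximating the scalar factors. So the smooth locus of $V$ satisfies weak approximation. By the second fact, applied to this locus, the rational points outside any thin set are dense in its real points.

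Given $\ell$, consider the following point of $V$. In each cluster put $1$ on the half of the indices where $\ell_i$ is largest and $-1$ on the other half, and on $C_*$ put $\operatorname{sgn}\ell_i$. At this point $a(\ell)=b(\ell)=|\ell|$. In particular $a(\ell)\not\equiv0$ on $V$ if $\ell\notin\Lambda$. If $|\ell|\ge3$, then near this point
\[F_\ell(T):=T^p+(a(\ell)-T)^p-b(\ell)\ge2(a(\ell)/2)^p-b(\ell)>0\qquad(T\in\R).\]
The point is a limit of smooth real points, as one sees by rescaling an opposite pair in each cluster. So $F_\ell$ has no real root on a Zariski dense set of real points, and hence no root in $\Q(V)$. The rational points at which $F_\ell$ has a rational root therefore form a thin set.

We conclude that there is an $R$-generic configuration $(k^0,\xi)$ satisfying (a)--(d). For an indeterminate $L'$ and $3\le|\ell|\le R$, the polynomial $F_\ell$ of the configuration $(k^0,L'\xi)$ has no root in $\Q(L')$. Indeed, its leading coefficient $p\,a(\ell)$ is nonzero at $L'=1$, so a root would specialize to a rational root there. By Hilbert's irreducibility theorem, $(k^0,L'\xi)$ is $R$-generic for infinitely many $L'\in\N$. We take $k=L_0k^0$ and $L=L_0L'$, where $L_0$ is a common denominator of $(k^0,\xi)$.
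\end{proof}

\section{Normal form and modulation equations}\label{sec:normal}
In this section, we first show that the Birkhoff normal form of every order consists of smoothing maps. This follows from the bilinear estimate in \cite{HK} and the periodicity of the linear flow.

\begin{proposition}\label{prop:normal}
Let $R\ge4$. There are a real Hamiltonian $Z=Z_4+\dots+Z_R$, where $Z_d$ is a sum of resonant monomials of degree $d$, and an analytic diffeomorphism $\Phi(u)=u+O(\norm u_s^2)$ near $0$ in $H_0^s$, commuting with translations, such that:

{\rm(a)} $\sg Z_d$ and the nonlinear Taylor terms of $\Phi$ are bounded polynomial maps $H_0^{s'}\to H_0^{s'+\delta}$ for $s'=s_0$ and $s'=s$. The coefficients of $Z_d$ are homogeneous of degree $-q(d-3)$ in the frequencies.

{\rm(b)} On trigonometric polynomials, up to terms of degree at least $R$,
\begin{equation}\label{eq:conj}
d\Phi(u)\big(\MC Lu+\sg Z(u)\big)=\MC L\Phi(u)-\tfrac12\px\big(\Phi(u)^2\big).
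\end{equation}

{\rm(c)} Near $0$ in $H_0^s$, $\Phi^{-1}S_H(2\pi)\Phi$ is the time $2\pi$ map of an ordinary differential equation
\begin{equation}\label{eq:ode}
\dot u=\sg Z(u)+\MC R(t,u),
\end{equation}
where $\MC R$ is smooth and $2\pi$-periodic in $t$, and $\MC R$, $\pt\MC R$, $d_u\MC R$ are $O(\norm u_s^{R-1})$.
\end{proposition}
\begin{proof}
Let $Y^{s'}\subset C_tH^{s'}$ and $Z^{s'}$ be the Bourgain-type solution and nonlinearity spaces of \cite{CKSTT1,HK}. For mean zero $u_1,u_2$ with frequencies of size $N_1,N_2$, \cite[Lemma 2.5]{HK} states that
\[\norm{P_{N_3}\px(u_1u_2)}_{Z^{-1/2}}\lesssim N_{max}^{1-j}\norm{u_1}_{Y^{-1/2}}\norm{u_2}_{Y^{-1/2}}.\]
As an estimate from $Y^{s'}\times Y^{s'}$ to $Z^{s'+\delta}$, this has the constant $N_{max}^{\delta+1-j}$ if $s'\ge-\frac12$ and $N_{max}^{\delta-j-2s'}$ otherwise. Both are summable by \eqref{eq:delta}. The usual contraction argument shows that $u\mapsto S_H(t)u-e^{t\MC L}u$ is analytic from a neighborhood of $0$ in $H_0^{s'}$ to $C([0,2\pi];H_0^{s'+\delta})$.

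Call a polynomial map \emph{regular} if it has the bounds in (a). The formal Birkhoff algorithm removes the nonresonant part of the degree $d$ term $H_d$ of the current Hamiltonian by the time one map of a generator $\chi_d$, and leaves the resonant part $Z_d$. By translation invariance, each coefficient is a finite sum. Brackets raise the homogeneity in the frequencies by $1$ and denominators lower it by $p$, which gives the homogeneity in (a). There are no cubic resonances, so $Z_3=0$.

Suppose that the vector fields of the generators and resonant terms of degree less than $d$ are regular. Conjugating $S_H(t)$ by the corresponding analytic maps gives a flow $\widetilde S(t)$ whose nonlinear Taylor terms are regular, uniformly for $t\in[0,2\pi]$. On trigonometric polynomials, the term of degree $d-1$ in $e^{-t\MC L}\widetilde S(t)-\exp(t\sg Z_{<d})$ is
\[G_t(u)=\int_0^te^{-t'\MC L}\sg H_d(e^{t'\MC L}u)\,dt'.\]
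So $G_t$ is regular. Since all linear frequencies are integers,
\[\sg Z_d=\frac1{2\pi}G_{2\pi},\qquad\pm\sg\chi_d=\frac1{2\pi}\int_0^{2\pi}(G_t-t\sg Z_d)\,dt.\]
These are regular too, and (a), (b) follow by induction.

Finally, $\exp(-2\pi\sg Z)\Phi^{-1}S_H(2\pi)\Phi=\mathrm{id}+F$, where $F$ is analytic and $O(\norm u_s^R)$. Let $\chi$ be smooth, equal to $0$ near $t=0$ and to $1$ near $t=2\pi$. The vector field generating the isotopy $\exp(t\sg Z)\circ(\mathrm{id}+\chi(t)F)$, extended periodically, satisfies (c).
\end{proof}

From now on $(k,\xi)$ and $L$ are as in Proposition \ref{prop:freq}, and $n_i=L\xi_i$. Let $H_{\MC S}$ be the space of real functions with frequencies in $\MC S=\{\pm k_i,\pm n_i\}$. We write $v$ for its elements and $z$ for those of its orthogonal complement. Put
\[\ep=L^{-\delta/(2r)},\qquad\la=\ep^{r/2},\qquad\rho=\ep^{1/2}L^{-s},\qquad\eta=L^{-q}\rho.\]
The low modes will have size $\ep$ and the high modes size $\rho$. By \eqref{eq:delta},
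\begin{equation}\label{eq:sizes}
\rho L^{s_0}\le L^{-\delta}=\ep^{2r},\qquad\rho^2\le L^{j-2\delta}\le L^{q-2-2\delta},\qquad\eta^2\le L^{-q-2}.
\end{equation}
Moreover, $\rho/\ep\to0$ if $s>0$, and $\rho/\ep\to\infty$ if $s\le0$.

For a polynomial $F$ in the Fourier coefficients of $v$, let $[F]$ be the sum of the absolute values of its monomials at $|v_{k_i}|=\ep$, $|v_{n_i}|=\rho$. This norm is submultiplicative. For polynomials, $F=O(X)$ means $[F]\lesssim X$. All degrees will be bounded independently of $L$.

A quantity is called \emph{negligible} if it is $O(L^C\ep^{R/2})$ with $C$ independent of $R$. Negligible quantities will be compared with finitely many powers of $L$, whose exponents depend only on $j,s,s_0,\delta,r$. We fix $R\ge2r$ so large that they are smaller than all these powers.

For the low modes we use the signed actions $I_i=|v_{k_i}|^2/k_i$ and the products $w_\alpha=\prod_{i\in C_\alpha}v_{k_i}$.

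\begin{lemma}\label{lem:structure}
{\rm(a)} $\sg Z(v)\in H_{\MC S}$ and $\sg Z(v+z)=\sg Z(v)+\MC B(v)z+\MC Q(v,z)$. Here $\MC B(v)$ is a skew-symmetric Fourier multiplier and $\MC Q$ is at least quadratic in $z$. These polynomial maps are bounded on $H_0^s$, uniformly in $L$.

{\rm(b)} $(\sg Z(v))_{k_i}=O(\ep^3)$ and $(\sg Z(v))_{n_i}=O(L^{-\delta}\rho)$.

{\rm(c)} $Z(v)$ is a polynomial in the squared moduli of the modes, the three cluster products and their conjugates. Moreover,
\[Z(v)=Z^0(I)-2\sum_{\alpha=1,2}A_r(k^{(\alpha)})\operatorname{Re}w_\alpha+O(\ep^{r+2}),\]
where $Z^0(I)=-\frac12\sum k_ik_lB_{il}(k)I_iI_l+O(|I|^3)$ is a polynomial independent of $L$.
\end{lemma}
\begin{proof}
By Remark \ref{rem:generic}, no monomial of $Z$ has exactly one frequency outside $\MC S$, and those with exactly two are multiples of some $|z_n|^2$. This gives (a). The same remark gives the first assertion of (c).

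By Proposition \ref{prop:normal} (a) and polarization, the coefficient of $u_{m_1}\cdots u_{m_d}$, $d\ge2$, in the $m$-th component of $\sg Z$ or of $\Phi$ is
\begin{equation}\label{eq:crude}
O\big(|m|^{-s_0-\delta}|m_1|^{s_0}\cdots|m_d|^{s_0}\big).
\end{equation}
Each high factor thus contributes $\rho L^{s_0}\le L^{-\delta}$, and a high output needs at least one such factor. This proves (b). It also shows that a monomial of $Z$ with both low and high factors is $O(L^{-\delta})$. A monomial with $d\ge4$ factors, all high, is $O(\rho^dL^{-q(d-3)})=O(\rho^4L^{-q})=O(L^{-\delta})$ by homogeneity and \eqref{eq:sizes}.

It remains to compute the low coefficients. By \eqref{eq:conj}, the quadratic term of $\Phi$ is $\Phi_2(u)=\frac12\sum_{m+m'\ne0}D(m,m')u_mu_{m'}e^{\ii(m+m')x}$, and $\sg Z_4$ is the resonant part of $-\px(u\Phi_2(u))$. This gives the quadratic part of $Z^0$. Next, for $E\subsetneq C_\alpha$, compare the coefficients of $v^E=\prod_{i\in E}v_{k_i}$ in \eqref{eq:conj}. Such a monomial can occur in $\sg Z$ only if $|E|=r-1$. Hence its coefficient in $\Phi$ obeys the recursion \eqref{eq:tree} for $|E|\le r-2$, and for $|E|=r-1$ its coefficient in $\sg Z$ is $-\ii a_EA_r$. So $w_\alpha$ has the coefficient $-A_r(k^{(\alpha)})$ in $Z$. All other low monomials which depend on the angles have degree at least $r+2$.
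\end{proof}

The bound \eqref{eq:crude} is far too weak to detect the transfer in the high cluster. For this we use modified actions, modelled on the wave action of modulation theory \cite{Hayes}. Let $\MC L_{lo}$ be the part of $\MC L$ acting on the low modes, and let $\MC D$ denote differentiation of polynomials along the vector field $\MC L_{lo}v+\sg Z(v)$. By Lemma \ref{lem:structure} (b), $[\MC DF]\lesssim[F]$.

\begin{proposition}\label{prop:modulation}
There are polynomials $y_1,\dots,y_r$ and real-valued polynomials $J_1,\dots,J_r,\MC M,\MC N,\MC N'$ on $H_{\MC S}$ such that, with $w=y_1\cdots y_r$:

{\rm(a)} $y_i=v_{n_i}+O(L^{-\delta}\rho)$, $\ n_iJ_i=|y_i|^2+O(L^{-q}\rho^2)$ and $\MC M=\sum k_iI_i+O(\ep^3)$.

{\rm(b)} $\MC D\MC M$ and $\MC D(J_i-J_l)$ are negligible, and
\begin{equation}\label{eq:action}
\MC DJ_i=-2L^{-q(r-3)}\big(A_r(\xi)\operatorname{Im}w+O(L^{-q}\rho^r)\big).
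\end{equation}

{\rm(c)} Up to an error $O(L^{-1-q-\delta}\rho)$,
\begin{equation}\label{eq:phase}
\MC Dy_i=-\ii y_i\Big(L^{2-q}\sum_l\xi_i\xi_lB_{il}(\xi)J_l+\beta_0n_i^{1-q}\MC M+\beta_1n_i^{-1-q}(\MC N+\MC D\MC N')\Big).
\end{equation}
Here $\MC N,\MC N'$ involve only the low modes and do not depend on $L$, and $\MC N-\sum k_i^3I_i$ is a polynomial in $I,w_\alpha,\bar w_\alpha$ whose terms have degree at least four in $v$.
\end{proposition}
\begin{proof}
Let $\Gamma=\Z^r/\Z\one$, where $\one=(1,\dots,1)$. Give $v_{\pm n_i}$ the \emph{charge} $\pm e_i\in\Gamma$, and give the low variables charge zero. Let $|\gamma|$ be the least $\ell^1$ norm of a representative of $\gamma\in\Gamma$. Since $r$ is even, $|\gamma|$ modulo $2$ is additive. In this proof we write $a(\gamma)=\sum\gamma_i\xi_i$ and $b(\gamma)=\sum\gamma_i\xi_i^p$. By genericity, for $|\gamma|\le R$, we have $a(\gamma)\ne0$ if $\gamma\ne0$, and $a(\gamma)^p\ne b(\gamma)$ if $|\gamma|\ge2$.

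Write the Taylor polynomial of $\Phi(v)$ of degree $R-1$ as
\[\sum_{\gamma,k}U_{\gamma,k}(v)e^{\ii mx},\qquad m=La(\gamma)+k,\]
where $U_{\gamma,k}$ collects the monomials of charge $\gamma$ whose low frequencies add up to $k$. Here $k=O(1)$, $U_{0,0}=0$ and $U_{-\gamma,-k}=\overline{U_{\gamma,k}}$. Put $y_i=U_{e_i,0}$. By \eqref{eq:crude}, the nonlinear part of $U_{\gamma,k}$ is $O(\ep^2)$ if $\gamma=0$ and $O(L^{-\delta}\rho)$ otherwise. This gives the first claim in (a). The operator $\MC D$ preserves $\gamma$ and $k$, so \eqref{eq:conj} and \eqref{eq:crude} imply, up to a negligible error,
\begin{equation}\label{eq:profile}
\MC DU_{\gamma,k}=\ii\big(m^p-L^pb(\gamma)\big)U_{\gamma,k}-\frac{\ii m}2\sum_{\substack{\gamma'+\gamma''=\gamma\\k'+k''=k}}U_{\gamma',k'}U_{\gamma'',k''}.
\end{equation}
We suppress negligible errors below.

\textbf{Step 1: size of the profiles.} Let $x_d$ be the maximum of $L^{-q}[U_{\gamma,k}]$ over $|\gamma|\ge d$ and all $k$, and let $\tilde x_d$ be the same maximum restricted to $k\ne0$. We claim that
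\begin{equation}\label{eq:size}
x_d\lesssim\eta^d,\qquad\tilde x_d\lesssim L^{1-q}\eta^d\qquad(1\le d\le r+2).
\end{equation}
We know that $x_1\lesssim\eta$. For $|\gamma|\ge2$ we have $|m^p-L^pb(\gamma)|\sim L^p$. Since $\MC D$ is bounded, \eqref{eq:profile} gives
\[x_d\lesssim(L^{-q}+x_1)x_d+\sum_{0<d'<d}x_{d'}x_{d-d'}\qquad(d\ge2),\]
and the first bound follows by induction.

If $|\gamma|=1$ and $k\ne0$, then $|m^p-L^pb(\gamma)|\sim L^q$. By parity, the sum in \eqref{eq:profile} is $O(\rho+L^{2q}\eta^3)=O(\rho)$. Hence $\tilde x_1\lesssim L^{1-q}\eta+\tilde x_2$. When $k\ne0$, one of $k',k''$ is nonzero, so
\[\tilde x_d\lesssim(L^{-q}+\tilde x_1)x_d+x_1\tilde x_d+\sum_{0<d'<d}\tilde x_{d'}x_{d-d'}\qquad(d\ge2).\]
The case $d=2$ gives $\tilde x_2\lesssim L^{-q}\eta^2+\eta\tilde x_1$, and therefore $\tilde x_1\lesssim L^{1-q}\eta$. Induction completes the proof of \eqref{eq:size}.

\textbf{Step 2: leading terms.} Define $T_{e_i}=y_i$, $T_{-e_i}=\bar y_i$ and, for $2\le|\gamma|\le r$,
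\[T_\gamma=\frac{a(\gamma)}{2(a(\gamma)^p-b(\gamma))}\sum T_{\gamma'}T_{\gamma''},\]
where $\gamma',\gamma''\ne0$, $\gamma'+\gamma''=\gamma$ and $|\gamma'|+|\gamma''|=|\gamma|$. Thus $T_\gamma$ is homogeneous of degree $|\gamma|$ in $(y,\bar y)$ and has real coefficients. For $1\le|E|\le\frac r2$, the coefficient of $\prod_{i\in E}y_i$ in $T_{\one_E}$ is $W_E$. We have
\begin{equation}\label{eq:leading}
U_{\gamma,0}=L^{q(1-|\gamma|)}T_\gamma+O(\eta^{|\gamma|})\qquad(1\le|\gamma|\le r),
\end{equation}
that is, the relative error is $O(L^{-q})$. This follows from \eqref{eq:profile} by induction. Indeed, by \eqref{eq:size}, the term with $\MC D$ has relative size $O(L^{-p})$. The products containing a zero charge have relative size $O(L^{-q})$, and the other products with $k'\ne0$ have relative size $O(L^{2-2q})$. Those with $|\gamma'|+|\gamma''|>|\gamma|$ have relative size $O(\eta^2)$, by parity.

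\textbf{Step 3: the actions.} For a real odd function $\psi(\gamma,k)$, put
\[\MC A_\psi=\frac12\sum_{(\gamma,k)\ne0}\frac{\psi(\gamma,k)}m|U_{\gamma,k}|^2.\]
The linear term in \eqref{eq:profile} does not contribute to $\MC D\MC A_\psi$, and symmetrization gives
\begin{equation}\label{eq:wave}
\MC D\MC A_\psi=\frac\ii6\sum\big(\psi(\gamma,k)+\psi(\gamma',k')+\psi(\gamma'',k'')\big)U_{\gamma,k}U_{\gamma',k'}U_{\gamma'',k''},
\end{equation}
where the three indices add up to zero. In particular $\MC D\MC A_\psi$ is negligible if $\psi$ is additive.

Let $\MC M=\MC A_\psi$ with $\psi=k$. Let $J_i=\MC A_{\psi_i}$, where $\psi_i(\gamma)$ is the average of the $i$-th coordinates of the shortest representatives of $\gamma$. Then $\psi_i-\psi_l$ is additive, and $\psi_i(e_l)$ is $1$ for $l=i$ and $0$ otherwise. From \eqref{eq:size} and \eqref{eq:sizes} we obtain the rest of (a), the first part of (b), and
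\begin{equation}\label{eq:M}
\MC M=\sum_{k>0}|U_{0,k}|^2+O(L^{-q}\rho^2).
\end{equation}

Now take $\psi=\psi_i$ in \eqref{eq:wave}. The coefficient vanishes if one of the charges is zero. It also vanishes if $|\gamma|+|\gamma'|+|\gamma''|<r$, since any shortest representatives then add up to zero in $\Z^r$. By \eqref{eq:size}, \eqref{eq:leading} and parity,
\[\MC DJ_i=\frac\ii6L^{-q(r-3)}\Big(\sum\big(\psi_i(\gamma)+\psi_i(\gamma')+\psi_i(\gamma'')\big)T_\gamma T_{\gamma'}T_{\gamma''}+O(L^{-q}\rho^r)\Big),\]
where the charges are nonzero, add up to zero and have total length $r$. The sum has degree $r$, charge zero and real coefficients, and it changes sign under conjugation. It is therefore a multiple of $w-\bar w$. The coefficient of $w$ is
\[6\sum_{\{E,E',E''\}}\big(\psi_i(\one_E)+\psi_i(\one_{E'})+\psi_i(\one_{E''})\big)W_EW_{E'}W_{E''},\]
summed over the partitions of $\{1,\dots,r\}$ into three nonempty sets. Here we have included the partitions with a part larger than $\frac r2$; they have total length less than $r$ and contribute zero.

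By \eqref{eq:tree}, this is a sum over trees with a marked internal vertex. Fix a tree and sum over the marked vertex. Each internal edge contributes $\psi_i(\one_E)+\psi_i(\one_{E^c})=0$, and the leaves contribute $\sum_l\psi_i(e_l)=1$. So the coefficient is $6A_r(\xi)$, which proves \eqref{eq:action}.

\textbf{Step 4: the phases.} Write $n=n_i$. By \eqref{eq:profile} with $(\gamma,k)=(e_i,0)$, \eqref{eq:size} and \eqref{eq:leading},
\begin{equation}\label{eq:Dy}
\MC Dy_i=-\ii n\Big(L^{-q}\sum_lB_{il}(\xi)|y_l|^2y_i+\sum_{k\ne0}U_{0,-k}U_{e_i,k}+O(L^{-2q}\rho^3)\Big).
\end{equation}
For $k\ne0$, \eqref{eq:profile} and \eqref{eq:size} give
\[U_{e_i,k}=D(n,k)\Big(U_{0,k}y_i+\sum_{k'\ne0}U_{0,k-k'}U_{e_i,k'}\Big)+O(L^{1-2q}\rho).\]
We iterate this once, using $D(n,k)=n^{1-q}/(pk)+O(L^{-q})$. Up to $O(L^{1-2q}\rho)$, the second sum in \eqref{eq:Dy} becomes
\[y_i\sum_{k>0}B(n,k)|U_{0,k}|^2-y_i\frac{n^{2-2q}}{p^2}\sum_{\substack{k+k'+k''=0\\kk'k''\ne0}}\frac{U_{0,k}U_{0,k'}U_{0,k''}}{kk'}.\]
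The last sum vanishes by symmetrization. We insert \eqref{eq:B}, \eqref{eq:M} and (a). The resulting errors in $\MC Dy_i$ are $O\big((L^{-2-q}+L^{1-2q}\rho^2)\rho\big)$, which is acceptable by \eqref{eq:sizes}. This gives \eqref{eq:phase} with $\sum_{k>0}k^2|U_{0,k}|^2$ in place of $\MC N+\MC D\MC N'$.

At the cost of $O(L^{-\delta})$, we discard from this last polynomial the terms which contain high modes or have degree at least $R$. Let $\MC N$ be the resonant part of what remains. It has the stated form by Remark \ref{rem:generic}. On the nonresonant part, differentiation along $\MC L_{lo}$ is invertible. Differentiation along $\sg Z$, with the high modes set to zero, commutes with it and raises the degree. A finite Neumann series therefore writes the nonresonant part as $\MC D\MC N'+O(L^{-\delta})$.
\end{proof}

\section{Energy transfer when $j\ge2$}\label{sec:transfer}
In this section, we construct the solution. The low clusters will be governed by the Hamiltonian
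\begin{equation}\label{eq:h}
h(\vt,P)=\frac12\sum_{\alpha,\alpha'}a_{\alpha\alpha'}P_\alpha P_{\alpha'}+\Omega P_2+h_1\cos\vt_1+h_2\cos\vt_2
\end{equation}
on $\T^2\times\R^2$, whose time variable we denote by $\tau$. They act on the high cluster through
\[f(P)=\Sigma_3(k^{(1)})P_1+\Sigma_3(k^{(2)})P_2.\]
On a part of a level set $\{h=E_0\}$ where $\partial_{P_2}h>0$, we use $\zeta=(\vt_1,P_1)$ as the coordinate and $\vt_2$ as the independent variable. Let $\Pi$ be the map from $\vt_2=0$ to $\vt_2=2\pi$. The following lemma is proved in Appendix \ref{sec:horseshoe}.

\begin{lemma}\label{lem:horseshoe}
Let $a_{11}$, $a_{12}$, $\Sigma_3(k^{(1)})$ and $h_1$ be nonzero. There are $\Omega$ and $E_0$ such that the following holds for all small $h_2\ne0$. There exist $N_*\in\N$, $\bar f\in\R$, $c_0>0$, a smooth chart $\zeta\mapsto(\zeta^u,\zeta^s)$ onto a neighborhood of $[-2,2]^2$, and compact sets $Q_\pm\subset Q=[-1,1]^2$ on which $\Pi^{N_*}$ is defined, such that:

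{\rm(a)} $\Pi^{N_*}(Q_\pm)\subset[-2,2]\times[-\frac12,\frac12]$. For each sign, every arc in $Q$ joining $\zeta^u=-1$ to $\zeta^u=1$ has a subarc in $Q_\pm$ whose image joins the lines $\zeta^u=-2$ and $\zeta^u=2$.

{\rm(b)} On $Q_\pm$, $d\Pi^{N_*}$ maps the cone $|d\zeta^s|\le|d\zeta^u|$ into the cone $|d\zeta^s|\le\frac12|d\zeta^u|$, and multiplies $|d\zeta^u|$ by at least $3$ on it.

{\rm(c)} Along the $N_*$ periods of every orbit starting in $Q_\pm$, $\ \pm\int(f-\bar f)\,d\tau\ge2c_0$.
\end{lemma}

We first tune the low modes. For $i\in C_1\cup C_2$ choose $\iota_i$ with $k_i\iota_i>0$, and put $h_\alpha=-2A_r(k^{(\alpha)})\prod_{i\in C_\alpha}(k_i\iota_i)^{1/2}$. We fix $\iota_i$ on $C_1$, then $\Omega$ and $E_0$, and then take $\iota_i$ so small on $C_2$ that Lemma \ref{lem:horseshoe} applies. By Proposition \ref{prop:freq} (c), there are $\iota_l>0$, $l\in C_*$, such that the linear parts of the two functions $\one_{C_\alpha}\cdot\nabla Z^0$ vanish at $\iota$. These linear parts are independent and $\la=o(\ep^2)$. So the implicit function theorem gives $I^*=\ep^2(\iota+o(1))$ with
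\[\one_{C_1}\cdot\nabla Z^0(I^*)=0,\qquad\one_{C_2}\cdot\nabla Z^0(I^*)=\la\Omega.\]
We introduce coordinates by
\[I=I^*+\la(P_1\one_{C_1}+P_2\one_{C_2})+L^{-1}K,\qquad\vt_\alpha=\arg w_\alpha,\qquad\hat v_i=v_{n_i}/\rho,\]
where $K$ is orthogonal to $\one_{C_1},\one_{C_2}$. We complete $\vt$ to a system of angles $(\vt,\phi)$ for the low modes. By Lemma \ref{lem:structure} (c) and Taylor's formula,
\[\MC E:=\la^{-2}\big(Z(v)-Z^0(I^*)\big)=h(\vt,P)+o(1)\]
in $C^2$ on bounded sets of $(\vt,P,K,\hat v)$. In the time $\tau=\la t$, the equation $\dot v=\sg Z(v)$ takes the form
\begin{equation}\label{eq:reduced}
\frac{d\vt}{d\tau}=\partial_P\MC E,\quad\frac{dP}{d\tau}=-\partial_\vt\MC E,\quad\frac{dK}{d\tau}=0,\quad\frac{d\hat v}{d\tau}=o(1),\quad\frac{d\phi}{d\tau}=O(\la^{-1}).
\end{equation}
The right sides do not depend on $\phi$. The last two bounds hold in $C^1$, by Lemma \ref{lem:structure} (b). The function $\MC E$ is exactly conserved by \eqref{eq:reduced}.

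We now turn to solutions $v+z$ of the full equation \eqref{eq:ode}. We use $\vt_2$ as the independent variable and replace the coordinate $P_2$ by $\MC E$. The dependent variables are then
\[\zeta,\qquad\mathsf y=(K,\ L(\MC E-E_0),\ \hat v),\qquad(\phi,t,z).\]
A \emph{block} is a piece of a solution on which $\vt_2$ increases from $2\pi N_*n$ to $2\pi N_*(n+1)$. For a tangent vector, put
\[\mathsf n=|d\mathsf y|+L^{-1}\big(|d\phi|+|dt|+\norm{dz}_s\big).\]
Given $\varkappa>0$, a $C^1$ arc in a section $\vt_2\in2\pi N_*\Z$ is \emph{admissible} if it is parametrized by $\zeta^u\in[-1,1]$, satisfies $|\zeta^s|\le1$, and its tangent vectors satisfy $|d\zeta^s|\le|d\zeta^u|$ and $\mathsf n\le\varkappa|d\zeta^u|$.

\begin{lemma}\label{lem:steer}
Restrict to a region where $\mathsf y$ is bounded and $\norm z_s$ is negligible. There is $\varkappa=o(1)$ such that the following holds for large $L$. For each sign, every admissible arc has a subarc whose image after one block is admissible, and on each of the corresponding blocks
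\begin{equation}\label{eq:control}
\pm\int(f(P)-\bar f)\,dt\ge c_0\la^{-1}.
\end{equation}
These blocks last a time $\sim\la^{-1}$, and $\hat v$ varies by $o(1)$ on the union of the arc and these blocks.
\end{lemma}
\begin{proof}
In this region $\norm v_s\lesssim\ep^{1/2}$, so $\MC R$ and its first derivatives are negligible. Our changes of coordinates cost only fixed powers of $L$. By Lemma \ref{lem:structure} (a), the equation for $v$ differs from \eqref{eq:reduced} by terms which are negligible in $C^1$, and the linearized equation for $z$ is skew-symmetric in $dz$ up to negligible terms. Hence, over a block starting in $Q_\pm$, $(\vt,P)$ follows the flow of $h$ up to $o(1)$ and $\mathsf y$ changes by $o(1)$. This gives \eqref{eq:control} and the duration of the block.

Since $L^{-1}\la^{-1}=o(1)$, the variational equations give $d\mathsf n/d\vt_2\le o(1)(|d\zeta|+\mathsf n)$. Also, $d\zeta$ solves the variational equation of $h$ up to an error $o(1)(|d\zeta|+\mathsf n)$. Thus there is $\omega_L=o(1)$ such that, at the end of the block,
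\[|d\zeta_{end}-d\Pi^{N_*}d\zeta|\le\omega_L(|d\zeta|+\mathsf n),\qquad\mathsf n_{end}\le\mathsf n+\omega_L(|d\zeta|+\mathsf n).\]
Let $\varkappa=\omega_L^{1/2}$ and take the subarc given by Lemma \ref{lem:horseshoe} (a). Its image crosses the interval $[-1,1]$ in $\zeta^u$ and has $|\zeta^s|\le1$. By Lemma \ref{lem:horseshoe} (b), $|d\zeta^u|$ is at least doubled, and both cone conditions are preserved. The part of the image with $|\zeta^u|\le1$ is therefore admissible. The last assertion follows from $\varkappa=o(1)$.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\ep_0>0$. Choose, in this order, $r$, $R$, the configuration and the horseshoe as above. Fix $\sigma_0\in(0,\frac14)$ so small that $\mu_{\sigma_0}^\xi$ and $\mu_{1-\sigma_0}^\xi$ are within $\ep_0$ of $\mu_0$ and $\mu_1$. Our initial admissible arc is given by $\zeta^u\in[-1,1]$ and
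\begin{gather*}
t=\vt_2=\zeta^s=0,\qquad\phi=0,\qquad K=0,\qquad z=0,\qquad\MC E=E_0,\\
\hat v_i=\big(\xi_i(\sigma_0+d_i)/N\big)^{1/2}.
\end{gather*}
Along a solution, we evaluate the polynomials of Proposition \ref{prop:modulation} at $e^{t\MC L_{lo}}v(t)$. Since $\MC L_{lo}$ commutes with $\sg Z$ on $H_{\MC S}$, their time derivatives are given by $\MC D$ up to negligible errors, as long as $z$ is negligible and $\mathsf y$ is bounded. Define $\sigma$ and $\theta$ by
\[J_1=\frac{\rho^2}{LN}(\sigma+d_1),\qquad\theta=\arg w+\beta_1\Sigma_{-1-q}(\xi)L^{-1-q}\MC N'.\]
Then $\sigma(0)=\sigma_0+o(1)$, and $\theta=\arg(\hat v_1\cdots\hat v_r)+o(1)$ while all $|\hat v_i|\sim1$. The relevant rates are
\[g_*=L^p\eta^{r-2},\qquad\kappa=-\beta_1\Sigma_{-1-q}(\xi)L^{-1-q}\la,\qquad\nu_*=L^{1-q}(\rho^2+\ep^2),\qquad\upsilon=\frac{g_*|\kappa|}{\nu_*}.\]
By \eqref{eq:sizes} and $r\ge6$, we have $g_*\le L^{-3-q}$ and $|\kappa|/\nu_*\gtrsim\la L^{2\delta-q}$. Hence
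\begin{equation}\label{eq:rates}
g_*=o(|\kappa|),\qquad\kappa=o(\nu_*),\qquad\nu_*=o(\la),\qquad L^{-q}=o(|\kappa|/\nu_*).
\end{equation}
Also, $\upsilon^{-1}$ is bounded by a power of $L$ whose exponent is independent of $R$.

\textbf{Step 1: a priori bounds.} We apply Lemma \ref{lem:steer} repeatedly, with signs to be chosen in Step 3, as long as every point of the current arc satisfies
\begin{equation}\label{eq:stop}
t\le L\upsilon^{-1}\qquad\text{and}\qquad\tfrac12\sigma_0\le\sigma\le1-\sigma_0.
\end{equation}
Let us check by a continuity argument that the hypotheses of the lemma persist. By Lemma \ref{lem:structure} (a),
\[\frac d{dt}\norm z_s\lesssim\norm z_s^2+\ep^{(R-1)/2}.\]
So $z$ remains negligible for $t\le2L\upsilon^{-1}$. Then the changes in $K$, $L\MC E$, $\MC M$ and $J_i-J_l$ are negligible as well. Hence, up to negligible errors,
\begin{equation}\label{eq:Ji}
J_i=\frac{\rho^2}{LN}(\sigma+d_i'),
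\end{equation}
where $d_i'=d_i+o(1)$ is constant along each solution. By Proposition \ref{prop:modulation} (a),
\begin{equation}\label{eq:modulus}
|\hat v_i|^2=\xi_i(\sigma+d_i)/N+o(1).
\end{equation}
Thus $\mathsf y$ is bounded and $|\hat v_i|\sim1$ until the end of the last block. All $o(1)$ terms are uniform over the solutions and times considered.

\textbf{Step 2: the slow equations.} By the form of $\MC N$, we have $\MC N=\text{const}+\la(f(P)+o(1))$. Inserting this and \eqref{eq:Ji} into Proposition \ref{prop:modulation}, we obtain along each solution
\begin{equation}\label{eq:slow}
\begin{split}
\dot\sigma&=g(\sigma)\sin\theta+O(L^{-q}g_*),\\
\dot\theta&=\nu(\sigma)+\kappa\big(f(P)-\bar f+o(1)\big).
\end{split}
\end{equation}
Here $g(\sigma)=-2NA_r(\xi)g_*\prod_i\big(\xi_i(\sigma+d_i')/N\big)^{1/2}$, and $\nu$ is the affine function
\[\nu(\sigma)=-L^{1-q}\Big(\frac{\rho^2}N\sum_{i,l}\xi_i\xi_lB_{il}(\xi)(\sigma+d_l')+\ep^2\Big(\beta_0\Sigma_{1-q}(\xi)\sum_ik_i\iota_i+o(1)\Big)\Big),\]
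in which the $o(1)$ term is constant in time. Recall that $\rho/\ep$ tends to $0$ or to $\infty$. By Proposition \ref{prop:freq} (b) and (d),
\[|g|\sim g_*,\qquad|g'|\lesssim g_*,\qquad|\nu|\sim\nu_*,\qquad|\nu'|\lesssim\nu_*,\]
and the signs of $g$ and $\nu$ are the same for all our solutions. We remove the oscillation of $\sigma$ by setting
\[\tilde\sigma=\sigma+\frac{g(\sigma)}{\nu(\sigma)}\cos\theta=\sigma+o(1).\]
By \eqref{eq:slow} and \eqref{eq:rates}, the errors $O(L^{-q}g_*+g_*^2/\nu_*)$ in its derivative are $o(\upsilon)$, and so
\begin{equation}\label{eq:drift}
\frac{d\tilde\sigma}{dt}=-\frac{g(\sigma)\kappa}{\nu(\sigma)}\big(f(P)-\bar f\big)\sin\theta+o(\upsilon).
\end{equation}

\textbf{Step 3: the feedback.} Let $\theta_n$ be the value of $\arg(\hat v_1\cdots\hat v_r)$ at one point of the $n$-th arc. In Lemma \ref{lem:steer} we choose the sign of $-(g\kappa/\nu)\sin\theta_n$, or either sign if this vanishes. On all the resulting blocks, $\sin\theta=\sin\theta_n+o(1)$. Along each block, $g/\nu$ is constant up to a factor $1+o(1)$. So \eqref{eq:control} and \eqref{eq:drift} show that the increment of $\tilde\sigma$ over the block is at least
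\[\upsilon\int\big(c|\sin\theta|-o(1)\big)\,dt\]
for some $c>0$ independent of $L$. Since $|\dot\theta|\sim\nu_*$, we have $\int_0^t|\sin\theta|\,dt'\gtrsim t-O(\nu_*^{-1})$. Summing over the blocks and using $\upsilon=o(\nu_*)$, we find $c'>0$ such that
\[\sigma(t)\ge\sigma_0+c'\upsilon t-o(1)\]
at every point of every arc constructed.

Each block lasts a time $\sim\la^{-1}$, so the procedure stops. On the last arc $\sigma\le1-\sigma_0+o(1)$, and the preceding inequality shows that the bounds $t\le L\upsilon^{-1}$ and $\sigma\ge\frac12\sigma_0$ in \eqref{eq:stop} still hold. So the last arc contains a point with $\sigma>1-\sigma_0$. Take the solution through that point and a time $T\in2\pi\N$ in its last block. Then $\sigma(T)=1-\sigma_0+o(1)$.

\textbf{Step 4: return to the equation.} Let $u(t)=S_H(t)\Phi(v(0))$. By Proposition \ref{prop:normal} (c), $u(T)=\Phi(v(T)+z(T))$. At the times $0$ and $T$, the high modes of $v$ have $H^s$ norm $\sim\ep^{1/2}$, and $u$ differs from them by $O(\ep)$ in $H^s$. By \eqref{eq:modulus},
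\[\ep^{-1}\mu_L[u(0)]\to\mu_{\sigma_0}^\xi,\qquad\ep^{-1}\mu_L[u(T)]\to\mu_{1-\sigma_0}^\xi\]
in total variation as $L\to\infty$.

For $m\in\N$, the function $\tilde u(t,x)=m^qu(m^pt,mx)$ also solves \eqref{eq:kdv} on $\T$, and
\[\mu_{mL}[\tilde u(m^{-p}t)]=m^{2(q+s)}\mu_L[u(t)].\]
Since $q+s>0$, we can choose $m$ with $m^{2(q+s)}\ep\to1$. For large $L$, the distributions of $\tilde u$ at the times $0$ and $m^{-p}T$ are then within $2\ep_0$ of $\mu_0$ and $\mu_1$. The flow is continuous on $H_0^s$ \cite{Hirayama,Kato,HK}, so the same holds with $3\ep_0$ after we replace the data by a nearby trigonometric polynomial. As $\ep_0$ was arbitrary, the theorem follows.
\end{proof}

\appendix
\section{}\label{sec:horseshoe}
Here we construct the horseshoe. We use the Poincar\'e--Melnikov theorem, by which a nondegenerate critical point of the Melnikov potential yields a transverse homoclinic orbit for all small nonzero values of the perturbation parameter \cite[Section 4.5]{GH}. We also use the construction of a horseshoe near such an orbit by the inclination lemma \cite[Section 6.5]{KH}.

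\begin{proof}[Proof of Lemma \ref{lem:horseshoe}]
After translating $\vt_1$ by $\pi$ if necessary, we may assume that $a_{11}h_1>0$. Put $E_0=h_1$. For $h_2=0$ and $P_2=0$, the variables $(\vt_1,P_1)$ form a pendulum with a saddle at the origin. Its two homoclinic loops $(\vt_1^\pm(\tau),P_1^\pm(\tau))$ do not depend on $\Omega$, and along them
\[\int_\R P_1^\pm\,d\tau=\pm\frac{2\pi}{a_{11}},\qquad\vt_2=\psi+\Omega\tau+\frac{a_{12}}{a_{11}}\vt_1^\pm(\tau),\quad\psi\in\T.\]
For large $\Omega$, we have $\partial_{P_2}h=\Omega+a_{12}P_1>0$ on the loops. Near them, we solve $h=E_0$ for $P_2=-\MC K(\zeta,\vt_2;h_2)$. The motion of $\zeta$ has the Hamiltonian $\MC K$, with time $\vt_2$. It is autonomous for $h_2=0$, and $\partial_{h_2}\MC K=\cos\vt_2/\partial_{P_2}h$. The Melnikov potentials of the two loops are therefore
\[\int\Big(\frac1{\Omega+a_{12}P_1^\pm}-\frac1\Omega\Big)\cos\vt_2\,d\vt_2=-\frac{a_{12}}\Omega\operatorname{Re}\Big(e^{\ii\psi}\int_\R P_1^\pm e^{\ii a_{12}\vt_1^\pm/a_{11}}e^{\ii\Omega\tau}\,d\tau\Big).\]
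The last integral is the Fourier transform of a nonzero, exponentially decaying function, so its real zeros in $\Omega$ are isolated. Fix a large $\Omega$ at which it is nonzero for both signs. Both potentials then have nondegenerate critical points in $\psi$. Hence, for small $h_2\ne0$, the hyperbolic fixed point $\zeta_0$ of $\Pi$ has two transverse homoclinic orbits, one near each loop.

Let $\bar f$ be the $\tau$-average of $f$ over the periodic orbit of $\zeta_0$, and let $G(\zeta)=\int(f-\bar f)\,d\tau$ over one period starting at $\zeta$. Then $G$ is smooth and $G(\zeta_0)=0$. The sums $\Delta_\pm$ of $G$ along the two homoclinic orbits converge geometrically, uniformly for small $h_2$. As $h_2\to0$, they tend to $\pm2\pi\Sigma_3(k^{(1)})/a_{11}$. We fix $h_2$ small and label the orbits so that $\pm\Delta_\pm>0$.

Choose coordinates near $\zeta_0$ in which the local unstable and stable manifolds are the axes. Scale $\zeta^u$ so that $[-2,2]$ is a short piece of the unstable manifold, and let $\zeta_\pm\in(-1,1)\times\{0\}$ be points of the two homoclinic orbits. Then scale $\zeta^s$ so that $Q$ is very thin. Let $Q_\pm$ be the component of $Q\cap\Pi^{-N_*}([-2,2]\times[-1,1])$ containing $\zeta_\pm$. For large $N_*$, transversality and the inclination lemma show that $Q_\pm$ is a thin strip along the stable manifold through $\zeta_\pm$, which crosses $Q$ from bottom to top and satisfies (a) and (b).

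An orbit starting in $Q_\pm$ follows the forward orbit of $\zeta_\pm$, and finally moves away from $\zeta_0$ inside $[-2,2]\times[-1,1]$. By hyperbolicity, the deviations from the homoclinic orbit are bounded by geometric series, and so is the omitted backward tail of that orbit. Therefore $\sum_{n=0}^{N_*-1}G\circ\Pi^n$ is as close to $\Delta_\pm$ on $Q_\pm$ as we please, once $Q$ is short and thin enough and $N_*$ is large. This proves (c) with $c_0=\frac14\min|\Delta_\pm|$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Abb} A. Abbondandolo, \emph{A symplectic Hilbert hotel}, arXiv:2611.29607.
\bibitem{Arnold} V. I. Arnold, \emph{Instability of dynamical systems with several degrees of freedom}, Soviet Math. Dokl. 5 (1964).
\bibitem{BG} J. Bernier and B. Gr\'ebert, \emph{Long time dynamics for generalized Korteweg--de Vries and Benjamin--Ono equations}, Arch. Ration. Mech. Anal. 241 (2021).
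\bibitem{Birch} B. J. Birch, \emph{Homogeneous forms of odd degree in a large number of variables}, Mathematika 4 (1957).
\bibitem{Bourgain1} J. Bourgain, \emph{Approximation of solutions of the cubic nonlinear Schr\"odinger equations by finite-dimensional equations and nonsqueezing properties}, Int. Math. Res. Not. (1994).
\bibitem{Bourgain2} J. Bourgain, \emph{Problems in Hamiltonian PDE's}, Geom. Funct. Anal., Special Volume (2000).
\bibitem{BrG} N. Br\"annstr\"om and V. Gelfreich, \emph{Drift of slow variables in slow-fast Hamiltonian systems}, Phys. D 237 (2008).
\bibitem{Chen1} X. Chen, \emph{Infinite cascades for the defocusing cubic half-wave equation on the torus}, arXiv:2609.24930.
\bibitem{Chen2} X. Chen, \emph{Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906.
\bibitem{CKSTT1} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Sharp global well-posedness for KdV and modified KdV on $\R$ and $\T$}, J. Amer. Math. Soc. 16 (2003).
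\bibitem{CKSTT2} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Symplectic nonsqueezing of the Korteweg--de Vries flow}, Acta Math. 195 (2005).
\bibitem{CKSTT3} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010).
\bibitem{GT} V. Gelfreich and D. Turaev, \emph{Unbounded energy growth in Hamiltonian systems with a slowly varying parameter}, Comm. Math. Phys. 283 (2008).
\bibitem{GG} P. G\'erard and S. Grellier, \emph{Effective integrable dynamics for a certain nonlinear wave equation}, Anal. PDE 5 (2012).
\bibitem{Giuliani} F. Giuliani, \emph{Transfers of energy through fast diffusion channels in some resonant PDEs on the circle}, arXiv:2009.04228.
\bibitem{GGMP} F. Giuliani, M. Guardia, P. Martin and S. Pasquali, \emph{Chaotic-like transfers of energy in Hamiltonian PDEs}, Comm. Math. Phys. 384 (2021).
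\bibitem{GHHMP} M. Guardia, Z. Hani, E. Haus, A. Maspero and M. Procesi, \emph{Strong nonlinear instability and growth of Sobolev norms near quasiperiodic finite-gap tori for the 2D cubic NLS equation}, J. Eur. Math. Soc. 25 (2023).
\bibitem{GK} M. Guardia and V. Kaloshin, \emph{Growth of Sobolev norms in the cubic defocusing nonlinear Schr\"odinger equation}, J. Eur. Math. Soc. 17 (2015).
\bibitem{GH} J. Guckenheimer and P. Holmes, \emph{Nonlinear Oscillations, Dynamical Systems, and Bifurcations of Vector Fields}, Springer, 1983.
\bibitem{Hani} Z. Hani, \emph{Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations}, Arch. Ration. Mech. Anal. 211 (2014).
\bibitem{Hayes} W. D. Hayes, \emph{Conservation of action and modal wave action}, Proc. Roy. Soc. London Ser. A 320 (1970).
\bibitem{Hirayama} H. Hirayama, \emph{Local well-posedness for the periodic higher order KdV type equations}, NoDEA 19 (2012).
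\bibitem{HK} S. Hong and C. Kwak, \emph{Global well-posedness and nonsqueezing property for the higher-order KdV-type flow}, J. Math. Anal. Appl. 441 (2016); arXiv:1511.03808.
\bibitem{Kato} T. Kato, \emph{Low regularity well-posedness for the periodic Kawahara equation}, Differential Integral Equations 25 (2012).
\bibitem{KH} A. Katok and B. Hasselblatt, \emph{Introduction to the Modern Theory of Dynamical Systems}, Cambridge University Press, 1995.
\bibitem{KVZ} R. Killip, M. Vi\c{s}an and X. Zhang, \emph{Low regularity conservation laws for integrable PDE}, Geom. Funct. Anal. 28 (2018).
\bibitem{Kuksin} S. Kuksin, \emph{Infinite-dimensional symplectic capacities and a squeezing theorem for Hamiltonian PDE's}, Comm. Math. Phys. 167 (1995).
\bibitem{MM} A. Maspero and F. Murgante, \emph{One dimensional energy cascades in a fractional quasilinear NLS}, preprint, 2024.
\bibitem{Serre} J.-P. Serre, \emph{Topics in Galois Theory}, 2nd ed., A K Peters, 2008.
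\bibitem{Skinner} C. M. Skinner, \emph{Forms over number fields and weak approximation}, Compositio Math. 106 (1997).
\bibitem{Staffilani} G. Staffilani, \emph{On the growth of high Sobolev norms of solutions for KdV and Schr\"odinger equations}, Duke Math. J. 86 (1997).
\bibitem{Weinberg} S. Weinberg, \emph{Infrared photons and gravitons}, Phys. Rev. 140 (1965).
\bibitem{ZS} V. E. Zakharov and E. I. Schulman, \emph{On additional motion invariants of classical Hamiltonian wave systems}, Phys. D 29 (1988).
\end{thebibliography}
\end{document}
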